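# Typical failure of linear response on an open set of smooth diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least three we construct an open set of $C^\infty$ diffeomorphisms, each having an attractor with a unique, exponentially mixing physical measure. For a generic smooth family in this set and a generic smooth observable, the mean of the observable is non-differentiable at Lebesgue almost every parameter. It is not differentiable in Whitney's sense on any parameter set of positive measure. The proof combines the invisibility mechanism of Ilyashenko and Negut with the Walsh expansion of a random perturbation.

## 1. Introduction

Let $f_t$ be a smooth family of dynamical systems with physical measures $\mu_{f_t}$. The linear response problem asks whether
$$R(t)=\int\varphi\,d\mu_{f_t}$$
is differentiable for smooth $\varphi$.

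**Previous results.** The answer is yes for uniformly hyperbolic attractors (Ruelle [14]) and for a class of rapidly mixing partially hyperbolic systems (Dolgopyat [7]). Ruelle suggested that it might remain yes much more generally, in Whitney's sense on a large set of parameters; see [1]. He later argued that exponential mixing and a stable dimension above $1/2$, or perhaps $3/2$, should generically produce linear response [15]. Dolgopyat [6, Question 13.3] asked whether the physical measure depends smoothly on a mostly contracting diffeomorphism.

The strongest negative results I know are the following.

* For transversal families of piecewise expanding interval maps, $R$ can fail to be Lipschitz on every set of positive measure (de Lima–Smania [5], after Baladi–Smania [3]). These maps are neither smooth nor invertible.
* For smooth unimodal families, the Hölder exponent $1/2$ occurs at special parameters (Baladi–Benedicks–Schnellmann [2]).
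* Zhang [16] constructed a mostly contracting skew product of $\mathbb T^3$ at which linear response fails, with arbitrarily small Hölder exponent. The failure persists under localized perturbations that preserve the skew product structure.
* Fu [8] obtained non-differentiability for affine random maps of the line, for certain observables with non-compact support.

Zhang [16, Further Aspect 2] posed the problem of constructing an *open set of diffeomorphisms* in which non-differentiability holds. We construct an open set in which it holds for generic maps, and at almost every parameter of generic families.

**Theorem.** Let $M$ be a closed manifold of dimension $d+1\ge3$ and let $\beta\in(\frac12,1)$. There are a nonempty $C^3$-open set $\mathcal U\subset\mathrm{Diff}^\infty(M)$ and a solid torus $V\subset M$, with $f(V)\subset\operatorname{int}V$ for all $f\in\mathcal U$, such that the following hold.

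**(a)** Every $f\in\mathcal U$ has a physical measure $\mu_f$ whose basin contains almost every point of $V$. It is exponentially mixing and depends continuously on $f$. The attractor is partially hyperbolic, and $\mu_f$ is an SRB measure with one positive and $d$ negative Lyapunov exponents. Its stable dimension exceeds $\lfloor d/2\rfloor-\frac1{10}$.

**(b)** Consider pairs consisting of a $C^\infty$ family $(f_t)_{t\in[0,1]}$ in $\mathcal U$ and a function $\varphi\in C^\infty(M)$. For a residual set of pairs, every subset of $[0,1]$ on which $R$ is $\beta$-Hölder has Lebesgue measure zero. Consequently, for every measurable $E\subset[0,1]$ and almost every $t\in E$,
$$\limsup_{E\ni t'\to t}\frac{|R(t')-R(t)|}{|t'-t|^\beta}=\infty .$$

**(c)** For generic $f\in\mathcal U$ there is no $r$ for which $g\mapsto\mu_g$ is $\beta$-Hölder at $f$ from the $C^r$ distance to the norm of $(C^r)^*$.

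Thus robust uniqueness, exponential mixing and arbitrarily large stable dimension do not give linear response, even generically and in Whitney's sense. I do not claim failure at every $f\in\mathcal U$. Nor do I address the convergence of the formal response series, which is the literal subject of the conjecture in [15].

**The idea.** Ilyashenko and Negut [9] use skew products over the solenoid in which the base digit selects the fibre map. One digit resets the fibre, and a certain region can be reached only after a long prescribed word. That region is therefore visited exponentially rarely: it is "invisible".

Here a contracting word resets the fibre, and a long expanding word then magnifies a parameter change of size $h$. Each such history has probability about $h$, so no single history destroys differentiability. We place independent random perturbations in tiny balls along the histories. Visiting the chain of balls attached to a history forces almost all of its word, as in [9]. This lets us isolate each history in one Walsh coefficient of $R(t+h)-R(t)$. There are about $1/h$ histories, so Parseval's identity gives an increment of about $h^{1/2}$.

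## 2. The open set

Fix $\varepsilon\in(0,\frac1{100})$ with $\frac12+7\varepsilon<\beta$. Let $D=\lfloor d/2\rfloor$, let $q$ be a large integer, and put
$$m=q^D,\quad a_0=\tfrac1{10q},\quad \tau=m^{-\varepsilon},\quad N=m^{1-\varepsilon},\quad N'=m^{1-\varepsilon/2},\quad\lambda=m^{-1/\varepsilon}.$$
We use maximum norms. Let $B=[-1,1]^d$ and $V=\mathbb T\times B$, with points $z=(y,p)$. Write $x=p_1$, let $e$ be the first basis vector of $\mathbb R^d$, and let $\Pi=ee^*$.

Let $I_-$ and $I_+$ be the arcs of length $\tau$ centred at $\frac14$ and $\frac12$. Take smooth $\chi_\pm:\mathbb T\to[0,1]$, equal to $1$ on $I_\pm$, supported in the concentric arcs of length $2\tau$, with $|\chi_\pm'|\le10/\tau$.

Let $O(y)$ be a smooth loop of rotations of the $(p_1,p_2)$-plane. It equals the rotation by $\pi/2$ outside $[\frac58,\frac78]$, makes $k_0$ turns with $|k_0|\le m$, and satisfies $\|O'\|\le100m$. Define
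$$c(y)=\tfrac12\big(\cos2\pi q^jy,\ \sin2\pi q^jy\big)_{j=0}^{D-1},$$
with a final zero if $d$ is odd, and
$$a(y)=a_0(1-\chi_-(y))+10^{-3}\lambda\chi_-(y),\qquad \Theta=Nx/a_0+N'y,$$
$$F(y,x)=\lambda\chi_-(y)\,x+a_0\chi_+(y)\sin\Theta\qquad(0\le y<1).$$
The model is
$$f_\circ(y,p)=\big(my,\ c(y)+a(y)O(y)p+F(y,x)e\big).$$

Each fibre map is an embedding: it is affine where $F=0$, and of Hénon type elsewhere. Its image lies within $3a_0$ of $c(y)$. If $y\ne y'$ and $my=my'$ in $\mathbb T$, then some $q^j(y-y')$ is a nonzero multiple of $1/q$ modulo $1$. Hence $|c(y)-c(y')|\ge1/q>6a_0$. So $f_\circ$ embeds $V$ into its interior.

Embed $V$ in the standard way in a chart $\mathbb R^{d+1}\subset M$. The image of the core circle is unknotted. For $d=2$ it is the $(m,1)$ torus knot, whose product framing has self-linking number $\pm(m-1)$. For $d\ge3$ there are only two classes of framings. In either case we can choose $k_0$ so that the framed image is isotopic to the framed core. By uniqueness of tubular neighbourhoods and isotopy extension, $f_\circ$ then extends to a diffeomorphism of $M$.

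Let $\mathcal U$ consist of the diffeomorphisms whose restriction to $V$ is at $C^3$ distance less than $\eta$ from $f_\circ$. We choose $q$ large and then $\eta$ small. Write $f=(Y,P)$ and lift to $\mathbb R\times B$ so that $|Y-my|\le\eta$.

## 3. Graphs and distortion

For the model, $|\partial_yP|\le C_0a_0m/2$ with an absolute constant $C_0$. Call a $C^1$ map $\gamma:\mathbb R\to B$ *admissible* if $|\gamma'|\le C_0a_0$. Since $\|\partial_pP\|\le2N\ll m$, every $f\in\mathcal U$ maps admissible graphs to admissible graphs.

Let $\gamma_i$ be the successive images of an admissible $\gamma_0$, and let $z_i=(y_i,\gamma_i(y_i))$ be an orbit. An orbit $z_0,\dots,z_n$ is determined by $f$, $\gamma_0$ and $y_n\in\mathbb R$. Put
$$s_i=\gamma_i'(y_i),\qquad J_i=\partial_yY+\partial_pY\,s_i,\qquad A_i=\partial_pP-s_{i+1}\partial_pY,$$
evaluated at $z_i$, and $A_{k,i}=A_{k-1}\cdots A_i$. Then $m-1\le J_i\le m+1$ and $\|A_i\|\le2N$. Moreover $\|A_i\|\le\frac14$ when $y_i\notin\operatorname{supp}\chi_+$.

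Suppose $f$ and $\gamma_0$ depend on a parameter, with $y_n$ held fixed. Denote parameter derivatives by dots, and put $v_i=\dot\gamma_i(y_i)$. Differentiation gives
$$v_{i+1}=A_iv_i+(\dot P-s_{i+1}\dot Y)(z_i),\tag{1}$$
and $\dot y_{i+1}=J_i\dot y_i+\partial_pY\,v_i+\dot Y$. Solving the latter backwards from $\dot y_n=0$ yields
$$|\dot z_i|\le C\sum_{k=i}^n2^{i-k}\big(|v_k|+\|\dot f\|_{C^0}\big).\tag{2}$$

Define the *contracting* and *expanding zones*
$$Z_-=\{y\in I_-\},\qquad Z_+=\{y\in I_+,\ |\cos\Theta|\ge\tfrac12\}.$$

**Lemma 1.** Let $(z_i)$ and $(\tilde z_i)$, $0\le i\le n$, be orbits on admissible graphs for $f,\tilde f\in\mathcal U$. Put
$$\Delta=|s_0-\tilde s_0|+\sum_i\operatorname{dist}(z_i,\tilde z_i)+n\|f-\tilde f\|_{C^1}.$$

(i) We have $\sum_{i<n}\big(|J_i-\tilde J_i|+\|A_i-\tilde A_i\|\big)\le C\Delta$.

Suppose also that $z_0,\dots,z_{n-1}\in Z_-\cup Z_+$, and put $g_i=|e^*A_{i,0}e|$.

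(ii) The ratio $g_{i+1}/g_i$ lies in $[\lambda/2,2\lambda]$ if $z_i\in Z_-$, and in $[N/4,2N]$ if $z_i\in Z_+$. Both $|e^*A_{k,i}e|$ and $\|A_{k,i}\|$ are within a factor $4$ of $g_k/g_i$.

(iii) We have $\|\tilde A_{k,i}-A_{k,i}\|\le C(e^{C\Delta}-1)\,g_k/g_i$.

*Proof.* The slope recursion $s_{i+1}=(\partial_yP+\partial_pP\,s_i)/J_i$ contracts $s_i$ by a factor less than $\frac12$. It is Lipschitz in the point and in $Df$. Summing gives (i).

In the zones, $A_i=\alpha_i(\Pi+B_i)$ with $\|B_i\|\le\frac1{100}$, where $\alpha_i=\lambda$ or $N/2\le|\alpha_i|\le N$. Such matrices preserve the cone of columns whose first entry is at least $50$ times each other entry in modulus. Acting on the right, they preserve the cone of rows whose first entry is at least $50$ times the sum of the moduli of the others.

Hence $|e^*A_{k,0}e|$ is within a factor $2$ of $|e^*A_{k,i}e|\,|e^*A_{i,0}e|$. Induction on $k$ gives $\|A_{k,i}\|\le2|e^*A_{k,i}e|$. This proves (ii).

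For (iii), expand the product of the matrices $A_l+(\tilde A_l-A_l)$ and apply (ii) to each unbroken block of $A$'s. Since $g_{l+1}/g_l\ge\lambda/2$, the error is at most
$$C\frac{g_k}{g_i}\Big(\prod_l\big(1+C\|\tilde A_l-A_l\|\big)-1\Big).$$
Now use (i). ∎

Unless stated otherwise, orbits start on the graph $\gamma_0\equiv0$, at $z_0=(w,0)$. An *$i$-interval* is a set $\{w:y_i(w)\in[k,k+1]\}$ with $k\in\mathbb Z$. Distances along graphs contract backwards. So Lemma 1(i) gives *bounded distortion*: $dy_i/dw$ varies by a bounded factor on any bounded number of adjacent $i$-intervals.

Let $\nu_{f,T}$ be the image under $f^T$ of Lebesgue measure on $\mathbb T\times\{0\}$.

## 4. The physical measure

**Lemma 2.** Part (a) of the Theorem holds. Moreover, uniformly in $f\in\mathcal U$,
$$|\nu_{f,T}(\varphi)-\mu_f(\varphi)|\le Ce^{-cT}\|\varphi\|_{C^1}.\tag{3}$$

*Proof.* We use standard pairs, in the spirit of [6]. The fibre $\{y=0\}$ is the local stable manifold of a hyperbolic fixed point of $f_\circ$. For $f$ it continues to a forward invariant $C^3$-small graph $y=y_f(p)$. After replacing $y$ by $y-y_f(p)$, we have $Y(0,p)=0$ and $Y(1,p)=m$. This change preserves horizontal circles and their Lebesgue measure.

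A *state* is an admissible graph $\gamma$ over $[0,1]$, with $|\gamma''|\le K_2$ and $|\gamma'''|\le K_3$, together with a probability density $u$ satisfying $|(\log u)'|,|(\log u)''|\le\sqrt\eta$.

The graph transform contracts each highest derivative by a factor less than $\frac12$. The inverse of $y\mapsto Y(y,\gamma(y))$ is $O(\eta)$-close to $y/m$ in $C^3$. Choose $K_2$, then $K_3$, then $\eta$. The image of a state is then a convex combination of $m$ states, its *children*, with weights $p_k=1/m+O(\sqrt\eta)$.

For two states let
$$\delta_i=\|\gamma^{(i)}-\tilde\gamma^{(i)}\|_\infty\quad(i=0,1,2),\qquad \delta_3=\|(\log u)'-(\log\tilde u)'\|_\infty.$$
By (1), their $k$-th children satisfy $\delta_0'\le2N\delta_0$, and $\delta'_0\le\delta_0/4$ for all but $3\tau m$ values of $k$. The chain rule gives
$$\delta_i'\le\tfrac12\delta_i+C(\delta_0+\dots+\delta_{i-1}),\qquad i=1,2,3.$$
Put $\mathsf d=\sum_i\kappa^i\delta_i$, with $\kappa$ small and independent of $\eta$. Then $\mathsf d'\le L_k\mathsf d$, where $L_k=m$ for the exceptional $k$ and $L_k=\frac34$ otherwise. For large $q$ we have $\sum_k\log L_k<0$. Hence $\frac1m\sum_kL_k^\alpha<1$ for some $\alpha\in(0,\frac12)$. Also
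$$|p_k-\tilde p_k|\le C\min(\sqrt\eta,\mathsf d)\le C\eta^{1/4}\mathsf d^\alpha.$$

So the Markov operator $\Psi\mapsto\sum_kp_k\Psi(\text{child}_k)$ multiplies $\alpha$-Hölder seminorms by at most $\frac1m\sum L_k^\alpha+C\eta^{1/4}<1$. The images of all states therefore converge exponentially fast, on $C^1$ functions, to one invariant measure $\mu_f$. This gives (3), and the uniformity in (3) gives continuity in $f$.

Suppose $\mu_f(\varphi)=0$ and $i\le k$. Decompose a state into its descendants at time $\lfloor(i+k)/2\rfloor$. On each piece, $\psi\circ f^i$ is nearly constant and $\varphi\circ f^k$ has small mean. So the integral of $(\psi\circ f^i)(\varphi\circ f^k)$ over the state is $O(e^{-c(k-i)})$ for $C^1$ functions $\psi,\varphi$.

Letting $i\to\infty$ with $k-i$ fixed gives exponential mixing. Taking $\psi=\varphi$ gives the strong law of large numbers on every horizontal circle. By Fubini, the basin has full measure in $V$.

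The invariant cone $|dp|\le C_0a_0|dy|$ gives a dominated splitting $E^{uu}\oplus E^{cs}$ on the attractor. As a limit of iterated states, $\mu_f$ has absolutely continuous conditional measures on strong unstable leaves [13], [4, §11.2]. Its $y$-marginal has density at most $2$. The exponents on $E^{cs}$ are those of the quotient cocycle $A$. They are negative because
$$\int\log\|A\|\,d\mu_f\le(1-4\tau)\log\tfrac14+4\tau\log m<0.$$

We have $\|A^{-1}\|\le30q$ off the supports of $\chi_\pm$, and $\|A^{-1}\|\le m^{3/\varepsilon}$ everywhere. So all exponents exceed $-\log(31q)$ for large $q$. By [10, 11], the entropy of this SRB measure equals its positive exponent, which is at least $\log(m-1)$. The entropy is also at most the stable dimension times the largest modulus of a negative exponent [11]. The stable dimension is thus at least $\log(m-1)/\log(31q)>D-\frac1{10}$. ∎

## 5. Reduction to a perturbation statement

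Fix $K\in\mathbb N$. For a pair $\mathfrak p=((f_t),\varphi)$, call a closed set $E\subset[0,1]$ *regular* if $|R(t)-R(t')|\le K|t-t'|^\beta$ on $E$. For a closed interval $I\subset[0,1]$ of positive length, let $H_I(\mathfrak p)$ be the supremum of the measures of regular subsets of $I$.

By (3), $R$ depends continuously on $\mathfrak p$ in the uniform norm. Lebesgue measure is upper semicontinuous under Hausdorff limits. Hence $H_I$ is upper semicontinuous in each $C^r$ topology, $r\ge3$.

**Proposition.** For every $r\ge3$ there is $c_r>0$ such that, for all $K$ and $I$, the smooth pairs with $H_I<(1-c_r)|I|$ are $C^r$-dense.

*Proof of (b) and (c), assuming the Proposition.* Let $\mathcal W$ be a nonempty open set of smooth pairs. Shrinking it, assume that it is $C^r$-open for some $r\ge3$. Put $H=H_{[0,1]}$ and $H_*=\inf_{\mathcal W}H$. Given $\delta>0$, choose $\mathfrak p\in\mathcal W$ with $H(\mathfrak p)<H_*+\delta$.

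There are an integer $k$ and a $C^r$-neighbourhood $\mathcal W'\subset\mathcal W$ of $\mathfrak p$ with the following property. For every regular set of every pair in $\mathcal W'$, the intervals $[i/k,(i+1)/k]$ that meet it have total length less than $H_*+\delta$. Otherwise a Hausdorff limit would give a regular set for $\mathfrak p$ of measure at least $H_*+\delta$.

The Proposition gives a $C^r$-open and dense set for each of these $k$ intervals. A pair of $\mathcal W'$ lying in all of them satisfies $H\le(1-c_r)(H_*+\delta)$. Letting $\delta\to0$ gives $H_*=0$.

Thus each set $\{H<1/k\}$ is open and dense in the $C^\infty$ topology. Intersecting over $k$ and $K$ proves the first assertion of (b). Since $R$ is bounded, the points of $E$ where the limsup is finite are covered by countably many sets on which $R$ is $\beta$-Hölder. This proves the second assertion.

For (c), fix $r$ and $K$. Consider the set of $f$ such that $\|\mu_g-\mu_f\|_{(C^r)^*}\le K\,d_{C^r}(f,g)^\beta$ for all $g\in\mathcal U$. It is closed, and by (b) it has empty interior. ∎

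## 6. Proof of the Proposition

Fix $r$, $K$, $I$, a pair $((f_t),\varphi)$ and an arbitrarily small $\delta>0$. We let an integer $\ell$ tend to infinity. Constants $C,c$, including those implicit in $\asymp$, may depend on the fixed data. They do not depend on $\ell$, $t$ or the random choices. The integers $L,L'$ below depend only on $r$ and $\mathcal U$.

### 6.1. The random perturbation

Let $\Lambda\ge m+1$ be an integer bounding the Lipschitz constants on $V$ of all maps in $\mathcal U$. Put
$$\rho=\Lambda^{-3\ell},\qquad\sigma=\rho^{100r},\qquad G=\sigma^{-(r+2)/\varepsilon},\qquad T=L\ell.$$
Choose $L$ so large that $m^T\ge G^2$ and the error in (3) is $O(G^{-5})$. Write $\nu_f=\nu_{f,T}$.

A *site* $Q$ consists of a point $z_Q$ of the grid of mesh $\rho$ in $V$ and an amplitude $a_Q\in[\rho^3/G,\rho^{r+1}]$ that is a power of $2$. Let $\psi_Q$ be a rescaled standard bump function, equal to $1$ within distance $2\rho$ of $z_Q$ and supported within distance $3\rho$.

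An orbit *visits* $Q$ if it lies in $\operatorname{supp}\psi_Q$ at some time in $[0,T)$. The $\rho$-neighbourhood of an orbit of length $T$ meets the supports of at most $C\ell^2$ sites.

Let $(\phi_k)$ be a standard nonnegative smooth partition of unity of mesh $\sigma$ in the variables $(y,x)$. Make the following independent choices.

* Take $\xi_0$ uniform in $[-2\delta,2\delta]$ and $\xi_1$ uniform in $[0,\delta]$.
* Declare each site *active* with probability $\varpi=\rho^{1/(4L)}$. Let $\mathcal A$ be the set of active sites.
* Take $\theta_0$ and all $\theta_Q$ uniform in $[0,1]$.
* Take fair bits $\omega_Q\in\{0,1\}$ and fair signs $\zeta_k$.

Define
$$\hat f_t=f_t+\Big(\xi_0+t\xi_1+\sum_{Q\in\mathcal A}\omega_Q\theta_Qa_Q\psi_Q\Big)e,\qquad \hat\varphi=\varphi+\sigma^{r+1}\sum_k\zeta_k\phi_k,\qquad h=\theta_0\rho^2/G.$$
Extend the perturbations outside $V$ using a fixed cutoff. Their $C^r$ size is $O(\delta)+O(\rho)$. Let $\hat R$ be the response function of the perturbed pair.

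We will show that for large $\ell$, and every $t$ in the left half of $I$,
$$\mathbb P\big(|\hat R(t+h)-\hat R(t)|>Kh^\beta\big)\ge 8c_r:=9^{-L'-3}.\tag{4}$$
By Fubini, some realization then has such an increment for a set of $t$ of measure at least $4c_r|I|$. A regular set must omit $t$ or $t+h$ for each such $t$. So it omits measure at least $2c_r|I|$ from $I$, which proves the Proposition.

Fix $t$ and put $\bar\xi=\xi_0+t\xi_1$. The event $|\bar\xi|\le\delta$ has probability $\frac12$. Condition on any such value of $\bar\xi$; then $\xi_1$ is still uniform in $[0,\delta]$. From now on,
$$f=f_t+\bar\xi e.$$

### 6.2. Reference orbits

Let $b=\lceil m^{1-2\varepsilon}\rceil$. For either sign, every $i$-interval for $f$ contains at least $b$ of the $(i+1)$-intervals on which $z_i\in Z_\pm$.

For $Z_-$ this is immediate. For $Z_+$, the derivative of $\Theta$ along an admissible graph lies in $[N'/2,2N']$. So the $y$-projection of the part of a unit graph in $Z_+$ contains intervals of length at least $1/N'\gg1/m$ and total length at least $\tau/10$. These contain at least $\tau m/20\ge b$ intervals of the next level.

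In each $i$-interval designate $b$ such children for each sign. Choose an auxiliary random point $w\in[0,1]$ by repeatedly selecting a designated child uniformly. Use the sign $-$ until the first level $j$ at which $g_j\le\sigma/G$ at the left endpoint of the selected interval. Use the sign $+$ from then on. Denote this law by $\mathbb P_w$.

Along the orbit of $w$, the sequence $g_i$ decreases until time $j$ and then increases. Let $n>j$ be the first later time with $g_n\ge\sigma$. By Lemma 1,
$$g_j\asymp\sigma/G,\qquad g_n\asymp\sigma.$$
Put $\bar y=y_n(w)$ and $J=\prod_{i<n}J_i$. For large $q$ we have
$$m+1\le(2\lambda)^{-2\varepsilon},\qquad m+1\le(N/4)^{1+3\varepsilon/2},\qquad 2N\le m.$$
So $(m+1)^j\le C(G/\sigma)^{2\varepsilon}$ and $(m+1)^{n-j}\le CG^{1+3\varepsilon/2}$. Therefore
$$m^n\ge cG,\qquad J\le(m+1)^n\le G^{1+4\varepsilon}.\tag{5}$$
In particular $n<T$.

The times $i\le n$ with $g_i\le\rho^rg_n$ form an interval $[i_-,i_+]$. The same rate estimates give
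$$(m+1)^{i_-}\le C(\sigma\rho^r)^{-2\varepsilon},\qquad (m+1)^{n-i_+}\le C\rho^{-2r},\qquad n-i_+\ge\ell.$$
The multiples of $\ell$ in $[i_-,i_+]$ are the *checkpoints* of $w$. To each checkpoint $i$ attach, by a fixed rule, a site $Q$ with
$$\operatorname{dist}(z_Q,z_i)\le\rho,\qquad a_Q\asymp\rho^2g_i/g_n.$$
Let $S=S(w)$ be the set of these sites. Then $|S|\le L$.

Call $w$ *non-recurrent* if $y_0,\dots,y_n$ are pairwise more than $\rho^{1/2}$ apart modulo $1$. In that case the sites are distinct, and the bounds on $i_\pm$ give
$$(m+1)^{n-|S|\ell}\le\sigma^{-1/10}.\tag{6}$$

We need three estimates for $\mathbb P_w$. Given the selected $i$-interval, each $(i+k)$-interval has conditional probability at most $b^{-k}$, and $b\ge(m+1)^{1/2}$. So $y_i$ lies in a prescribed interval of length $u$ with conditional probability at most $Cu^{1/2}$.

For $i'<i$, the derivative of $y_i-y_{i'}$ with respect to $y_i$ lies in $[\frac12,1]$. Union bounds therefore give, for independent $w,w'$,
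$$\mathbb P_w(w\text{ is recurrent})\le CT^2\rho^{1/4},\qquad\mathbb P\big(S(w)\cap S(w')\ne\emptyset\big)\le CT^2\rho^{1/2}\le\rho^{1/3}.\tag{7}$$

Finally, given the selected $i$-interval at a checkpoint, the site confines $w$ to boundedly many $(i+\ell)$-intervals. There are boundedly many choices for the first checkpoint and for the order of the sites. By (5) and (6), every set $S_0$ arising from a non-recurrent point satisfies
$$\mathbb P_w\big(w\text{ non-recurrent},\ S(w)=S_0\big)\le Cb^{-|S_0|\ell}\le C\sigma^{-1/10}G^{-1+2\varepsilon}.\tag{8}$$

### 6.3. A chain of sites is invisible

Let $\tilde f$ be any realization of $\hat f_t$ or $\hat f_{t+h}$. Then $\|\tilde f-f\|_{C^1}\le C\rho$. Let $\nu^S_{\tilde f}$ be the part of $\nu_{\tilde f}$ carried by orbits that visit every site of $S$, in any order and at any times.

**Lemma 3.** If $w$ is non-recurrent, then for each fixed $C_1$ and all large $\ell$,
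$$\nu^S_{\tilde f}\{\operatorname{dist}(y,\bar y)\le C_1\sigma\}\le\sigma^{4/5}/J.$$

*Proof.* Fix a visiting time $n_Q$ for each $Q\in S$. There are at most $T^L$ choices.

If $Q$ belongs to the checkpoint $i$, an orbit visiting $Q$ follows $z_i,\dots,z_{i+\ell}$ within distance $C\Lambda^\ell\rho=C\rho^{2/3}$. By non-recurrence, the time intervals $[n_Q,n_Q+\ell)$ must be disjoint. By Lemma 1(i), the expansion along the graph during such an interval is comparable to $J_Q=J_i\cdots J_{i+\ell-1}$.

We now use the level intervals of $\tilde f$. In an $n_Q$-interval $I'$, the points visiting $Q$ at time $n_Q$ are covered by boundedly many $(n_Q+\ell)$-intervals. Their total length is at most $C|I'|/J_Q$. Also, the intervals of any later level that meet a given level interval have total length at most $C$ times its length.

Apply these two facts to the visits in chronological order, omitting the last visit. The omission costs a factor at most $\Lambda^\ell$, and all remaining constraints end before time $T$. In each $T$-interval, the condition on $y_T$ selects a proportion at most $C\sigma$. By (6), the total measure is at most
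$$CT^L\Lambda^\ell\,\sigma\prod_{Q\in S}J_Q^{-1}\le CT^L\Lambda^\ell\,\sigma^{9/10}/J\le\sigma^{4/5}/J.\qquad∎$$

### 6.4. One history gives one Walsh coefficient

Evaluate the following sum along the reference orbit, where $(Y_t,P_t)=f_t$:
$$W=\sum_{i<n}e^*A_{n,i+1}\big(\partial_tP_t-s_{i+1}\partial_tY_t+\xi_1e\big).$$
It is affine in $\xi_1$, with coefficient $\sum_{i=1}^ne^*A_{n,i}e$. By Lemma 1(ii), the term $i=j$ dominates the sum of all the others. So this coefficient has modulus $\asymp G$.

Call $w$ *fast* if $|W|\ge\rho^{1/2}G$. For each $w$, this fails with $\xi_1$-probability $O(\rho^{1/2})$.

Call $w$ *clean* if no active site outside $S$ has support within distance $\rho$ of $z_0,\dots,z_n$. Given $S\subset\mathcal A$, this fails with probability at most $C\ell^2\varpi$.

**Lemma 4.** Suppose that $w$ is non-recurrent, fast and clean, and that $S\subset\mathcal A$. There is a $C^1$ function $X$ of $\theta_0$ and $(\theta_Q)_{Q\in S}$ with the following properties.

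(i) Each partial derivative of $X$ has modulus at least $\rho^3$ everywhere.

(ii) If $\omega_Q=1$ for all $Q\in S$, then
$$\nu^S_{\hat f_{t+h}}\{\operatorname{dist}(y,\bar y)\le\sigma,\ |x-X|\le C\sigma\}\ge c\sigma/J.$$

*Proof.* Consider the map
$$f^\theta=f_{t+h}+\Big(\bar\xi+h\xi_1+\sum_{Q\in S}\theta_Qa_Q\psi_Q\Big)e.$$
Its *central orbit* is the orbit starting on $\gamma_0\equiv0$ with $y_n=\bar y$. Let $X$ be the $x$-coordinate of this orbit at time $n$.

Deform $\theta$ from $0$ along a ray, for as long as the central orbit stays within $\rho$ of the reference orbit. By non-recurrence, up to time $n$ it meets each site of $S$ only at its checkpoint, where $\psi_Q=1$. Lemma 1(iii) applies with $\Delta=O(n\rho)$.

For $i\le k\le n$ we have $g_k/g_i\le\max(1,g_n/g_i)\le CG$. By (1), each site therefore contributes $O(\rho^2)$ to $v_k$, and the change of $h$ contributes $O(n\rho^2)$. By (2), the orbit moves by $O(n\rho^2)=o(\rho)$. So these estimates hold for all $\theta$.

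Let $Q$ belong to the checkpoint $i$. Formula (1) and Lemma 1 now give
$$\Big|\frac{\partial X}{\partial\theta_Q}\Big|=a_Q|e^*\tilde A_{n,i+1}e|\asymp\rho^2,\qquad\frac{\partial X}{\partial\theta_0}=\frac{\rho^2}G\big(W+O(n^2\rho G)\big).$$
This proves (i).

For (ii), put $\tilde f=\hat f_{t+h}$. Since $w$ is clean, the central orbit is also an orbit of $\tilde f$. Let $\Gamma$ be any admissible graph. For $u\in[0,1]$, consider the $\tilde f$-orbit starting on $u\Gamma$ with $y_n=\bar y$. Its variations satisfy $|v_0|\le1$ and $v_i=A^u_{i,0}v_0$.

Since $|Y-my|\le\eta$ for all maps in $\mathcal U$, the $y$-coordinates of this orbit are within $\eta$ of those of the reference orbit. Hence $\|A^u_i\|\le\frac14$ for $i<j$, and $\sum_{i\le j}|v_i|\le2$.

As long as $\sum_{i\le n}|v_i|\le3$ during the deformation, (2) bounds $\Delta$ relative to the reference orbit by a constant. Lemma 1 then gives $|v_i|\le Cg_i$, so $\sum_{i\le n}|v_i|\le2+C\sigma<3$. The bound on $\Delta$ holds at $u=0$. By continuity, $|v_i|\le Cg_i$ for all $u$.

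From the first checkpoint until time $n$ we have $g_i\le C\sigma$. By (2), the orbit starting on $\Gamma$ is within $C\sigma$ of the central orbit during this period. The same holds for every orbit on $\Gamma$ with $|y_n-\bar y|\le\sigma$. All these orbits visit every site of $S$ and end in the box in (ii). Their expansion along the graph is $\asymp J$ by Lemma 1(i).

Apply this to $\Gamma=\tilde\gamma_{T-n}(\cdot+k)$ for $0\le k<m^{T-n}$, where $\tilde\gamma_{T-n}$ is the image of the zero graph under $\tilde f^{T-n}$. Let $I_k$ be the corresponding $(T-n)$-interval. We obtain sets of initial points that are disjoint modulo $1$ and have lengths at least $c\sigma|I_k|/J$. Since $\sum_k|I_k|=1$, (ii) follows. ∎

Fix $\xi_1$, $\mathcal A$ and $\theta$, and regard
$$Z(\omega,\zeta)=\nu_{\hat f_{t+h}}(\hat\varphi)-\nu_{\hat f_t}(\hat\varphi)$$
as a function on a discrete cube. Put $\chi_S=\prod_{Q\in S}(2\omega_Q-1)$, and let $\widehat Z(S,k)=\mathbb E_{\omega,\zeta}[Z\chi_S\zeta_k]$ be the Walsh coefficient.

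**Lemma 5.** Under the hypotheses of Lemma 4, with $\theta$-probability at least $1-\sigma^{1/4}$ there is $k$ such that
$$|\widehat Z(S,k)|\ge cG^{-1-5\varepsilon}.\tag{9}$$

*Proof.* We have $\widehat Z(S,k)=\sigma^{r+1}\mathcal M(\phi_k)$, where $\mathcal M$ is the signed measure
$$\mathcal M=\mathbb E_\omega\big[\chi_S(\nu_{\hat f_{t+h}}-\nu_{\hat f_t})\big]=\mathbb E_\omega\big[\chi_S(\nu^S_{\hat f_{t+h}}-\nu^S_{\hat f_t})\big].$$
To see the second equality, fix an initial point, one of the two parameters, and an order on $S$. If the orbit misses a site of $S$, flip the bit of the first missed site. This involution preserves the orbit and reverses $\chi_S$.

Let $\Phi_\theta$ be the sum of the boundedly many $\phi_k$ whose supports meet the box in Lemma 4(ii). It equals $1$ on that box and is supported within $C\sigma$ of $(\bar y,X)$.

In $\mathcal M(\Phi_\theta)$, the terms with parameter $t+h$ and $\omega|_S\equiv1$ contribute at least $2^{-L}c\sigma/J$.

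In every other term, the measure $\nu^S$ is independent of one of the variables of $X$. That variable is $\theta_0$ if the parameter is $t$, and $\theta_Q$ if $\omega_Q=0$. By Lemma 4(i), the average of $\Phi_\theta$ over that variable is at most
$$C\sigma\rho^{-3}\,\mathbf 1\{\operatorname{dist}(y,\bar y)\le C\sigma\}.$$
By Lemma 3, the total modulus of the other terms has $\theta$-expectation at most $C\sigma\rho^{-3}\sigma^{4/5}/J\le\sigma^{3/2}/J$.

By Markov's inequality, this modulus is at most $\sigma^{5/4}/J$ with probability at least $1-\sigma^{1/4}$. Then $\mathcal M(\Phi_\theta)\ge c\sigma/J$, so some $k$ has $|\widehat Z(S,k)|\ge c\sigma^{r+2}/J$. Now use $\sigma^{r+2}=G^{-\varepsilon}$ and (5). ∎

### 6.5. There are many large coefficients

Call $w$ *successful* if it satisfies the hypotheses of Lemma 4 and (9) holds for some $k$. Put
$$\Xi=\mathbb E_w\big[\varpi^{-|S(w)|}\mathbf 1\{S(w)\subset\mathcal A\}\big].$$
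Then $\mathbb E\,\Xi=1$. By (7),
$$\mathbb E\,\Xi^2=\mathbb E_{w,w'}\,\varpi^{-|S(w)\cap S(w')|}\le1+\varpi^{-L}\rho^{1/3}=1+o(1).$$

Let $\Xi'$ be the contribution to $\Xi$ of unsuccessful $w$. Its expectation over $(\xi_1,\mathcal A,\theta)$ is
$$\mathbb E_w\,\mathbb P\big(w\text{ unsuccessful}\mid S(w)\subset\mathcal A\big)=o(1),$$
by (7), the bounds for fast and clean points, and Lemma 5.

So with probability $1-o(1)$ we have $\Xi-\Xi'\ge\frac12$. On that event,
$$\mathbb P_w(w\text{ successful})\ge\tfrac12\varpi^L=\tfrac12\rho^{1/4}.$$
By (8), the number of distinct sets $S$ satisfying (9) is then at least
$$c\rho^{1/4}\sigma^{1/10}G^{1-2\varepsilon}\ge G^{1-3\varepsilon}.\tag{10}$$

### 6.6. From variance to probability

Choose $L'$ with $\varpi^{L'}\le G^{-7}$. Both $\varpi$ and $G$ are fixed powers of $\rho$, so $L'$ depends only on $r$ and $\mathcal U$. Write $Z=Z_1+Z_2$, where $Z_1$ is the contribution of orbits that visit at most $L'$ active sites.

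*The function $Z_1$ has degree at most $L'+1$.* Fix an initial point and one of the two parameters. The orbit is determined by the bits of the active sites it visits. So the set of $\omega$ producing a given orbit is a subcube defined by those bits, and its indicator has degree at most $L'$. The observable $\hat\varphi$ has degree one in $\zeta$.

*The function $Z_2$ is negligible.* Follow an orbit, revealing whether a site is active only when it is first visited. At most $C\ell^2$ sites are revealed, each active with conditional probability $\varpi$. More than $L'$ of them are active with probability at most $(C\ell^2\varpi)^{L'}\le G^{-6}$. Hence, with probability $1-o(1)$ over $(\xi_1,\mathcal A,\theta)$,
$$\mathbb E_{\omega,\zeta}|Z_2|\le G^{-5}.\tag{11}$$

Fix $(\xi_1,\mathcal A,\theta)$ for which (10) and (11) hold. The Walsh coefficients of $Z$ and $Z_1$ differ by at most $G^{-5}$. By (9), (10) and Parseval's identity,
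$$\|Z_1\|_2\ge cG^{(1-3\varepsilon)/2}\,G^{-1-5\varepsilon}=cG^{-1/2-13\varepsilon/2}.$$

Bonami's inequality [12, Ch. 9] states that a function $g$ of degree at most $k$ on the uniform discrete cube satisfies $\mathbb Eg^4\le9^k(\mathbb Eg^2)^2$. The Paley–Zygmund inequality therefore gives
$$\mathbb P_{\omega,\zeta}\big(|Z_1|\ge\tfrac12\|Z_1\|_2\big)\ge9^{-L'-2}.$$

By (11), $|Z_2|\le G^{-4}$ outside an event of probability at most $G^{-1}$. By (3), $Z$ differs from $\hat R(t+h)-\hat R(t)$ by $O(G^{-5})$. Since $h\le1/G$ and $\beta>\frac12+7\varepsilon$, for large $\ell$ we obtain
$$|\hat R(t+h)-\hat R(t)|\ge G^{-1/2-7\varepsilon}>Kh^\beta$$
with $(\omega,\zeta)$-probability at least $9^{-L'-2}-o(1)$.

The conditioning on $\bar\xi$ costs a factor $\frac12$, and (10) and (11) cost a factor $1-o(1)$. This proves (4), the Proposition and the Theorem. ∎
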